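\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\mR}{\mathcal R}
\newcommand{\mE}{\mathcal E}
\newcommand{\mS}{\mathcal S}
\newcommand{\mD}{\mathcal D}

\begin{document}

\begin{abstract}
Let $H=(-\Delta)^m+V$ on $\R^n$, with $m\in\mathbb N$ and $n\geq 4m-1$. We find all $\alpha\geq0$ and $1\leq p\leq\infty$ for which $V\in C^\alpha$, together with decay and the usual spectral assumptions, forces the wave operators to be bounded on $L^p(\R^n)$. The condition is $\alpha\geq (n-1)|\frac12-\frac1p|-(2m-1)$, with strict inequality when $n$ is even and $p\in\{1,\infty\}$. When it fails, the wave operators are unbounded on $L^p$ for a generic $C^\alpha$ potential supported in the unit ball. We also prove the $L^1\to L^\infty$ dispersive estimate for $-\Delta+V$ with decaying $V\in C^{(n-3)/2}$ in every dimension $n\geq3$.
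\end{abstract}

\title[The sharp H\"older threshold for wave operators]{The sharp H\"older threshold for $L^p$ boundedness of wave operators for classical and higher order Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This paper concerns the equation
$$
i\psi_t=(-\Delta)^m\psi+V\psi,\qquad x\in\R^n,\quad m\in\mathbb N,\quad n\geq 4m-1,
$$
where $V$ is real, bounded and decaying. With $H_0=(-\Delta)^m$ and $H=H_0+V$, the wave operators are the strong $L^2$ limits
$$
W_\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}.
$$
Erdo\u{g}an, Goldberg and Green \cite{EGG} discovered that for $n>4m-1$ these operators can be unbounded on $L^p$ when $V$ is continuous and compactly supported. We determine exactly how much H\"older regularity rules this out. Set
$$
\alpha_p=(n-1)\Big|\frac12-\frac1p\Big|-(2m-1),\qquad a=\alpha_1=\alpha_\infty=\frac{n+1}2-2m.
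$$
Call a pair $(\alpha,p)\in[0,\infty)\times[1,\infty]$ \emph{good} if
$$
\alpha\geq\alpha_p,\quad\text{with strict inequality when $n$ is even and }p\in\{1,\infty\}.
$$
For integer $\alpha$, the space $C^\alpha$ consists of the functions with bounded continuous derivatives up to order $\alpha$; otherwise it is the usual H\"older space. Let $X_\alpha$ be the Banach space of real $C^\alpha$ functions supported in the closed unit ball. We say that zero is \emph{regular} if $Hu=0$ has no nonzero solution with $|u(x)|\les\la x\ra^{2m-n}$, where $\la x\ra=(1+|x|^2)^{1/2}$.

\begin{theorem}\label{thm:main}
Let $m\in\mathbb N$, $n\geq4m-1$, $\alpha\geq0$ and $1\leq p\leq\infty$.
\begin{enumerate}[i)]
\item If $(\alpha,p)$ is not good, then $W_\pm$ are unbounded on $L^p(\R^n)$ for every $V$ in a dense $G_\delta$ subset of $X_\alpha$.
\item There is $\beta=\beta(n,m)$ with the following property. If $(\alpha,p)$ is good, $V$ is real, $\la x\ra^\beta V\in C^\alpha(\R^n)$, $H$ has no positive eigenvalues and zero is regular, then $W_\pm$ are bounded on $L^p(\R^n)$. When $\alpha=0$ one may replace $C^0$ by $L^\infty$.
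\end{enumerate}
\end{theorem}

The set in i) contains arbitrarily small potentials, and these satisfy the spectral assumptions in ii). The two parts are therefore complementary. For example, under the spectral assumptions, the wave operators of $-\Delta+V$ are bounded on $L^p$ for all bounded compactly supported $V$ if and only if $|\frac12-\frac1p|\leq\frac1{n-1}$.

The closest earlier result is the following.

\begin{theorem}[Theorem 1.1 in \cite{EGG}]\label{thm:EGG}
If $n>4m-1$, $\frac{2n}{n-4m+1}<p\leq\infty$ and $0\leq\alpha<a-\frac np$, then some real compactly supported $V\in C^\alpha$ has wave operators that are unbounded on $L^p$.
\end{theorem}

Since $\alpha_p=a-\frac{n-1}p$ for $p\geq2$, part i) gains $\frac1p$ of a derivative over Theorem~\ref{thm:EGG} and enlarges its range to $p>\frac{2(n-1)}{n-4m+1}$. It also supplies counterexamples for $p<2$, and at the endpoint $\alpha=a$ in even dimensions.

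Positive results go back to Yajima \cite{Yaj} for $m=1$ and to Erdo\u{g}an and Green \cite{EG1,EG2} for $m>1$. When $n>4m-1$ they ask that a weighted version of $V$ have Fourier transform in $L^r$, with $r$ equal or close to $\frac{n-1}{n-2m}$. This holds when $V$ has more than $\frac n{n-1}a$ derivatives in a weighted $L^2$ space. The same condition is the high energy hypothesis in the recent work \cite{CMY}. It was suggested in \cite{EGG} that this amount of smoothness is not sharp. Part ii) lowers the H\"older exponent to $\alpha_p$, and for $n=4m-1$ it removes, for bounded potentials, the small amount of smoothness assumed in \cite{EG1}. We have not tried to optimize $\beta$, which is larger than in those papers. No smoothness is needed when $2m<n<4m-1$, see \cite{EG1,EG2}.

Bounds for $W_\pm$ yield dispersive estimates through the intertwining identity
\begin{equation}\label{eq:inter}
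f(H)P_{ac}(H)=W_\pm f(H_0)W_\pm^*.
\end{equation}
For $m=1$, Goldberg and Visan \cite{GV} showed that the $L^1\to L^\infty$ estimate can fail for $V\in C^\alpha$ when $\alpha<\frac{n-3}2$. The estimate has been conjectured to hold at $\alpha=\frac{n-3}2$, see for instance \cite{MV}. Our estimates prove this, even though for even $n$ the wave operators themselves may be unbounded on $L^1$ and $L^\infty$ at this regularity.

\begin{theorem}\label{thm:disp}
Let $m=1$ and $n\geq3$. If $V$ is real, $\la x\ra^\beta V\in C^{\frac{n-3}2}(\R^n)$ with $\beta=\beta(n,1)$, and zero is regular, then $\|e^{-itH}P_{ac}(H)\|_{1\to\infty}\les|t|^{-\frac n2}$.
\end{theorem}

In odd dimensions the estimate at this regularity is known: see \cite{EG} for $n=5,7$ and Cheng, Huang, Huang and Zheng \cite{CHHZ} for general odd $n\geq5$. Cardoso, Cuevas and Vodev \cite{CCV} treated $\alpha>\frac{n-3}2$ for $n=4,5$. To our knowledge Theorem~\ref{thm:disp} is new for every even $n$.

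The threshold is decided by the first term of the Born series. The potentials in \cite{GV,EGG} oscillate on spherical layers and refocus a point source at the origin. We use paraboloidal layers, which turn a distant beam into a spherical wave. This produces the full loss of $(n-1)|\frac12-\frac1p|$ derivatives known for the wave equation and for Fourier integral operators \cite{Per,SSS}. The endpoint counterexample is a lacunary sum of spherical potentials. To pass to the whole wave operator we borrow the uniform boundedness and polynomial arguments of \cite{GV,EGG}.

In the positive direction, we reduce the first Born term to the case $m=1$, apply Yajima's formula for its kernel, and reach $\alpha=\alpha_p$ by real interpolation on spherical shells. For the later terms we use only $L^2$ estimates and the location of the kernel. Scattering a wave of frequency $L$ by potentials of frequency $\mu\leq L$ changes its direction by $O(\mu/L)$. The Cauchy--Schwarz inequality on the resulting region wastes about $L^{1/2}$, while each additional resolvent gains $L^{1-2m}$.

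Section~\ref{sec:free} collects estimates for the free operator. Sections~\ref{sec:fail} and~\ref{sec:bdd} prove parts i) and ii) of Theorem~\ref{thm:main}. Section~\ref{sec:disp} proves Theorem~\ref{thm:disp}.

\section{The free estimates}\label{sec:free}

We call an $L^2$ bounded operator $T$ bounded on $L^p$ if $\|Tf\|_p\les\|f\|_p$ for $f\in L^2\cap L^p$. A kernel is \emph{admissible} if its Schur norm $\sup_x\int|K|\,dy+\sup_y\int|K|\,dx$ is finite; it then defines a bounded operator on every $L^p$. We write $D=-i\nabla$, $\|u\|_{L^\infty_\sigma}=\|\la x\ra^\sigma u\|_\infty$ and $\mD=\{f:\widehat f\in C_c^\infty(\R^n\setminus\{0\})\}$.

Fix an even $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put $\psi(s)=\chi(s)-\chi(2s)$. The letters $L,L_0,\mu,\nu$ denote powers of two. Let $P_{\leq L}=\chi(|D|/L)$, $P_1=P_{\leq1}$, and $P_L=\psi(|D|/L)$ for $L\geq2$.

The number of derivatives and of explicit Born terms that we use is bounded in terms of $n$ and $m$. We fix $\sigma$ large enough for all of them, and then $\beta$ large compared with $\sigma$. All potentials are $O(\la x\ra^{-\beta})$.

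Let $\mR(\lambda)=(H_0-\lambda^{2m}-i0)^{-1}$, and let
$$
\mE(\lambda)f(x)=(2\pi)^{-n}\lambda^{n-1}\int_{S^{n-1}}e^{i\lambda\omega\cdot x}\widehat f(\lambda\omega)\,d\omega=e_\lambda*f(x)
$$
be the spectral density of $|D|$. By \cite[Lemmas 2.3 and 2.4]{EG2}, with $r=|x|$, the convolution kernels of these operators are
\begin{equation}\label{eq:kernels}
\mR(\lambda)(x)=e^{i\lambda r}r^{2m-n}F(\lambda r),\qquad e_\lambda(x)=\lambda^{n-1}\sum_\pm e^{\pm i\lambda r}F_\pm(\lambda r),
\end{equation}
where for $j\geq0$
$$
|F^{(j)}(s)|\les s^{-j}\la s\ra^a,\qquad |F^{(j+1)}(s)|\les s^{-j}\ \ (s\leq1),\qquad |F_\pm^{(j)}(s)|\les\la s\ra^{-\frac{n-1}2-j}.
$$
By the Bessel asymptotics, $s^{\frac{n-1}2}F_\pm(s)\to c_\pm\neq0$ as $s\to\infty$. From \eqref{eq:kernels} we get
\begin{equation}\label{eq:dR}
|\partial_\lambda^j\mR(\lambda)(x)|\les\lambda^{1-j}r^{1+2m-n}\la\lambda r\ra^{a+j-1},\qquad j\geq1,
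\end{equation}
and
\begin{equation}\label{eq:crude}
|\partial_\lambda^j\mR(\lambda)u(x)|\les\lambda^a\la x\ra^{j-\frac{n-1}2}\|u\|_{L^\infty_\sigma},\qquad\lambda\geq1,\ j\geq0.
\end{equation}
Call an operator family $\Gamma(\lambda)$ \emph{tame} if on every bounded subinterval of $(0,\infty)$ we have $\|\Gamma(\lambda)\|\les1$ and $\|\partial_\lambda^j\Gamma(\lambda)\|\les\lambda^{1-j}$ for $1\leq j\leq n+2$. Products of tame families are tame. By \eqref{eq:kernels} and \eqref{eq:dR}, $\mR(\lambda):L^\infty_\sigma\to L^\infty_{-\sigma}$ is tame.

We use the following standard facts from \cite{Agm} and \cite[Chapter XIV]{Hor}. First, for $\lambda\geq1$,
\begin{equation}\label{eq:lap}
\begin{gathered}
\|\la x\ra^{-1}\mR(\lambda)\la x\ra^{-1}\|_{2\to2}\les\lambda^{1-2m},\\
\|\la x\ra^{-1}\mE(\lambda)f\|_2\les\lambda^{\frac{n-1}2}\|\widehat f(\lambda\,\cdot)\|_{L^2(S^{n-1})}.
\end{gathered}
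\end{equation}
Second, the set $\mathcal N$ of $\lambda>0$ for which $\lambda^{2m}$ is an eigenvalue of $H$ is discrete in $(0,\infty)$, and $I+\mR(\lambda)V$ is invertible on $\la x\ra^nL^2$ for all other $\lambda>0$. Third, the wave operators are complete, and $W:=W_-$ satisfies
\begin{equation}\label{eq:stat}
Wf=\int_0^\infty(I+\mR(\lambda)V)^{-1}\mE(\lambda)f\,d\lambda
\end{equation}
for those $f\in\mD$ with $|\xi|\notin\mathcal N$ on the support of $\widehat f$. Such $f$ are dense in $L^2$. Since $W_+f=\overline{W\bar f}$, it is enough to study $W$.

The Born series is $I+\sum_{k\geq1}(-1)^kW_k$, where $W_k=W_k[V]=W_k[V,\dots,V]$ and
$$
W_k[U_1,\dots,U_k]=\int_0^\infty\mR(\lambda)U_1\cdots\mR(\lambda)U_k\,\mE(\lambda)\,d\lambda.
$$
To allow for the local singularity of the resolvent we use the norm
$$
\|u\|_{Y_\lambda}=\|\la x\ra^{-n}u\|_2+\lambda^{-\frac{n-1}2}\|\la x\ra^{-n}u\|_\infty.
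$$

\begin{lemma}\label{lem:L2}
Suppose that $|U|,|U_1|,\dots,|U_k|\leq\la x\ra^{-3n}$. For $\lambda\geq1$,
\begin{equation}\label{eq:Y}
|\mR(\lambda)Uu(x)|\les\lambda^a\la x\ra^{-\frac{n-1}2}\|u\|_{Y_\lambda},\qquad\|\mR(\lambda)Uu\|_{Y_\lambda}\les\lambda^{1-2m}\|u\|_{Y_\lambda}.
\end{equation}
For $L\geq2$, the operator $T=W_k[U_1,\dots,U_k]P_L$ and its kernel $K$ satisfy
\begin{gather}
\|T\|_{2\to2}\les L^{k(1-2m)},\label{eq:L2}\\
\la y\ra^{\frac{n-1}2}\|K(\cdot,y)\|_2+\la x\ra^{\frac{n-1}2}\|K(x,\cdot)\|_2\les L^{k(1-2m)+\frac n2}.\label{eq:rows}
\end{gather}
\end{lemma}

\begin{proof}
The kernel of $\mR(\lambda)$ is $O\big(r^{2m-n}\mathbf 1_{r<1/\lambda}+\lambda^ar^{-\frac{n-1}2}\big)$. The first summand has $L^1$ norm $O(\lambda^{-2m})$, and we pair it with the $L^\infty$ part of the norm. For the second we use Cauchy--Schwarz and $\int|x-z|^{1-n}\la z\ra^{-2n}dz\les\la x\ra^{1-n}$. This gives the first bound in \eqref{eq:Y}. The second follows from it and \eqref{eq:lap}, since $a=\frac{n-1}2+1-2m$. Also, \eqref{eq:lap}, Plancherel's theorem and \eqref{eq:kernels} give
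\begin{equation}\label{eq:E}
\int_1^\infty\|\mE(\lambda)f\|_{Y_\lambda}^2\,d\lambda\les\|f\|_2^2,\qquad\|e_\lambda(\cdot-y)\|_{Y_\lambda}\les\lambda^{\frac{n-1}2}\la y\ra^{-\frac{n-1}2}.
\end{equation}

Next we recall the Kato smoothing estimate
$$
\int_{L/2}^{2L}\|\la x\ra^{-n}\mR(\lambda)^*g\|_2^2\,d\lambda\les L^{2-4m}\|g\|_2^2.
$$
If $\widehat g$ vanishes for $L/4\leq|\xi|\leq4L$, it follows from $\|\mR(\lambda)^*g\|_2\les L^{-2m}\|g\|_2$. If $\widehat g$ is supported where $|\xi|\approx L$, note that in the variable $\lambda^{2m}$ the $L^2$-valued function $\la x\ra^{-n}\mR(\lambda)^*g$ is a boundary value of the Cauchy integral of $\frac1{2m}\lambda^{1-2m}\la x\ra^{-n}\mE(\lambda)g$. The estimate then follows from the $L^2$ boundedness of the Hilbert transform and the trace bound in \eqref{eq:lap}, which holds for all $\lambda\gtrsim1$. By duality,
$$
\Big\|\int_{L/2}^{2L}\mR(\lambda)U_1u_\lambda\,d\lambda\Big\|_2\les L^{1-2m}\Big(\int_{L/2}^{2L}\|u_\lambda\|_{Y_\lambda}^2\,d\lambda\Big)^{1/2}.
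$$
Use this for the leftmost resolvent in $T$, the second bound in \eqref{eq:Y} for the others, and then \eqref{eq:E}. We obtain \eqref{eq:L2} and the bound on $K(\cdot,y)$. If we use the first bound in \eqref{eq:Y} for the leftmost resolvent, and Cauchy--Schwarz in $\lambda$, we get $|Tf(x)|\les L^{k(1-2m)+\frac n2}\la x\ra^{-\frac{n-1}2}\|f\|_2$. This is the bound on $K(x,\cdot)$.
\end{proof}

The next lemma is a version, with operator norm hypotheses, of kernel estimates in \cite{Yaj,EG1,EG2}. Put
$$
\Theta_N(x,y)=\la x\ra^{-\frac{n-1}2}\la y\ra^{-\frac{n-1}2}\la|x|-|y|\ra^{-N}.
$$
Polar coordinates show that $\Theta_N$ is admissible for $N\geq n$.

\begin{lemma}\label{lem:kernel}
For $\Gamma(\lambda):L^\infty_{-\sigma}\to L^\infty_\sigma$, let $K(x,y)=\int_0^\infty[\mR(\lambda)\Gamma(\lambda)e_\lambda(\cdot-y)](x)\,d\lambda$.
\begin{enumerate}[i)]
\item If $L\geq1$, $\Gamma$ is supported in $[L/2,2L]$ and $\|\partial_\lambda^j\Gamma\|\leq1$ for $j\leq N$, then $|K|\les L^{2n}\Theta_N$.
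\item If $\Gamma$ is tame and vanishes for large $\lambda$, then $K$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda\approx L\in2^{\mathbb Z}$, $\ell=\min(L,1)$, and suppose that $L\la x\ra\gtrsim1$. Write $e^\pm_\lambda$ for the two summands of $e_\lambda$ in \eqref{eq:kernels}. Since $||x-z|-|x||\leq|z|$,
\begin{align*}
\int\big|\partial_\lambda^j\big(e^{-i\lambda|x|}\mR(\lambda)(x-z)\big)\big|\la z\ra^{-\sigma}dz&\les\ell^{-j}L^a\la x\ra^{-\frac{n-1}2},\\
\big\|\partial_\lambda^j\big(e^{\mp i\lambda|y|}e^\pm_\lambda(\cdot-y)\big)\big\|_{L^\infty_{-\sigma}}&\les\ell^{-j}L^{n-1}\la\ell y\ra^{-\frac{n-1}2}.
\end{align*}
If $\Gamma$ is supported in $[L/2,2L]$ and $\|\partial_\lambda^j\Gamma\|\les\ell^{-j}$ for $j\leq N$, integration by parts against $e^{i\lambda(|x|\pm|y|)}$ therefore gives
\begin{equation}\label{eq:dyadic}
|K(x,y)|\les L^{n+a}\la x\ra^{-\frac{n-1}2}\la\ell y\ra^{-\frac{n-1}2}\la\ell(|x|-|y|)\ra^{-N}.
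\end{equation}
This proves i).

For ii), write $K=K'+K''$ by inserting $\chi(\lambda\la x\ra)$ and $1-\chi(\lambda\la x\ra)$. The bound \eqref{eq:dyadic} applies to each dyadic piece of $K''$. For $L\leq1$ it bounds that piece by $L^{n-2m}L^n\Theta_n(Lx,Ly)$, whose Schur norm is $O(L^{n-2m})$. Since $n>2m$, the kernel $K''$ is admissible. Next,
$$
K'(x,y)=(2\pi)^{-n}\int e^{-iy\cdot\xi}b_x(\xi)\,d\xi,\qquad b_x(\xi)=\chi(|\xi|\la x\ra)\big[\mR(|\xi|)\Gamma(|\xi|)e^{i\xi\cdot(\cdot)}\big](x).
$$
By \eqref{eq:kernels}, \eqref{eq:dR} and tameness, the function $b(\zeta)=\la x\ra^{n-2m}b_x(\zeta/\la x\ra)$ is bounded, is supported in $|\zeta|\leq2$, and satisfies $|\partial^\gamma b(\zeta)|\les|\zeta|^{1-|\gamma|}$ for $1\leq|\gamma|\leq n+2$, uniformly in $x$. The piece of $b-b(0)\chi(|\cdot|)$ on $|\zeta|\approx2^{-j}$ has Fourier transform $O(2^{-j(n+1)}\la2^{-j}y\ra^{-n-2})$. Hence $|\widehat b(y)|\les\la y\ra^{-n-1}$, and
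$$
|K'(x,y)|\les\la x\ra^{2m-2n}\big\la y/\la x\ra\big\ra^{-n-1}.
$$
This is admissible, again because $n>2m$.
\end{proof}

In particular, $W_kP_{\leq L_0}$ has an admissible kernel for each $L_0$. With \eqref{eq:L2}, this shows that $W_k$ is bounded on $L^2$ and that $\|W_1[U]\|_{2\to2}\les\|U\|_{L^\infty_\beta}$. Finally, when tested against functions in $\mD$,
\begin{equation}\label{eq:W1}
\widehat{W_1[U]f}(\xi)=(2\pi)^{-n}\int\frac{\widehat U(\xi-\eta)\widehat f(\eta)}{|\xi|^{2m}-|\eta|^{2m}-i0}\,d\eta,\qquad\text{so that}\quad W_1[U]^*=-W_1[\overline U].
\end{equation}

\section{Failure of the $L^p$ bound}\label{sec:fail}

We show that $W_1$ can be unbounded and that the tail of the Born series is always bounded at high energy. We then rule out cancellation by the intermediate terms.

\subsection{The first term of the Born series}

\begin{prop}\label{prop:firstbad}
If $(\alpha,p)$ is not good, then $W_1[V]$ is unbounded on $L^p$ for some $V\in X_\alpha$.
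\end{prop}

\begin{proof}
By \eqref{eq:W1} we may assume $p\leq2$. Suppose that the claim is false. The uniform boundedness principle, applied to the continuous functionals $V\mapsto\la W_1[V]f,g\ra$, gives $\|W_1[V]\|_{p\to p}\les\|V\|_{C^\alpha}$ on $X_\alpha$. For real $V$, Stone's formula gives
$$
W_1[V]f-\overline{W_1[V]\bar f}=\frac{\pi i}m\mS[V]f,\qquad\mS[V]:=\int_0^\infty\lambda^{1-2m}\mE(\lambda)V\mE(\lambda)\,d\lambda.
$$
By linearity, every complex $V\in C^\alpha$ supported in the unit ball satisfies
\begin{equation}\label{eq:ubp}
\|\mS[V]\|_{p\to p}\les\|V\|_{C^\alpha}.
\end{equation}
Fix a nonzero smooth radial function $\varphi\geq0$ supported in $\frac12<|z|<1$.

\smallskip\noindent\emph{Case 1: $\alpha<\alpha_p$.} Let $\phi\geq0$ be smooth, supported in $|\eta|\leq\frac12$, and of integral one. With $\mathbf e=(1,0,\dots,0)$ and $L$ large, define
$$
\widehat f(\xi)=e^{iL|\xi|}\phi(\xi-L\mathbf e),\qquad\widehat g(\xi)=e^{iL|\xi|}\chi(|\xi|-L),
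$$
$$
V(z)=\varphi(z)|z|^{\frac{n-1}2}e^{-iL(z_1+|z|)}.
$$
Then $\|V\|_{C^\alpha}\les L^\alpha$. All derivatives of $L(|L\mathbf e+\eta|-L-\eta_1)$ are bounded on $|\eta|\leq1$, uniformly in $L$. So $f$ is a modulated translate of a function in a bounded set of Schwartz functions, and $\|f\|_p\les1$. Integrating by parts in $g=\int e^{iL\lambda}\chi(\lambda-L)e_\lambda\,d\lambda$ gives
$$
|g(x)|\les L^{n-1}\la Lx\ra^{-\frac{n-1}2}\la|x|-L\ra^{-n}\les1.
$$
Since $\|g\|_2\approx L^{\frac{n-1}2}$, we have $\|g\|_{p'}\les L^{(n-1)/p'}$.

The factors $e^{iL|\xi|}$ cancel in the pairing, and
$$
\la\mS[V]f,g\ra=(2\pi)^{-n}\int|\xi|^{1-2m}\phi(\xi-L\mathbf e)\int V(z)e^{iz\cdot\xi}e_{|\xi|}(z)\,dz\,d\xi.
$$
By \eqref{eq:kernels}, as $L\to\infty$ the inner integral is
$$
|\xi|^{\frac{n-1}2}\Big(\sum_\pm c_\pm\int\varphi(z)e^{iz\cdot(\xi-L\mathbf e)+i(\pm|\xi|-L)|z|}\,dz+o(1)\Big).
$$
The integral with the minus sign is $o(1)$ by nonstationary phase. In the other one the phase is at most $1$ in absolute value, so its real part is at least $\cos(1)\int\varphi$. Thus $|\la\mS[V]f,g\ra|\gtrsim L^a$. Now \eqref{eq:ubp} forces $\alpha\geq a-\frac{n-1}{p'}=\alpha_p$, a contradiction.

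\smallskip\noindent\emph{Case 2: $n$ even, $p=1$, $\alpha=a$.} Let $V_L(z)=L^{-a}\varphi(z)|z|^{n-1}e^{-2iL|z|}$, so that $\|\partial^\gamma V_L\|_\infty\les L^{|\gamma|-a}$. Since $a$ is positive and not an integer, the finite lacunary sums $\sum_L\pm V_L$ are uniformly bounded in $C^a$. Let $\widehat f(\xi)=\chi(2^{-J-1}|\xi|)$, so that $\|f\|_1\les1$, and put $h_L=\mS[V_L]f$ for $2\leq L\leq2^J$.

For radial $u$ we have $\mE(\lambda)u=c\lambda^{1-n}\big(\int ue_\lambda\big)e_\lambda$ with $c\neq0$. Hence
$$
P_Lh_L(x)=c\int\psi(\lambda/L)\lambda^{2-2m-n}\Big(\int V_Le_\lambda^2\,dz\Big)e_\lambda(x)\,d\lambda.
$$
Write $\lambda=L+s$ and $\Phi(s)=\int\varphi(z)e^{2is|z|}dz$. By \eqref{eq:kernels} and two integrations by parts in $|z|$, the quantity $L^{a+1-n}\int V_Le_{L+s}^2$ is $O(\la s\ra^{-2})$ for $-L/2\leq s\leq L$. For fixed $s$ it tends to $c_+^2\Phi(s)$. Since $\psi(1)=1$, dominated convergence gives, uniformly for $1\leq|x|\leq2$,
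$$
P_Lh_L(x)=cc_+^2|x|^{-\frac{n-1}2}\sum_\pm c_\pm e^{\pm iL|x|}\widehat\Phi(\mp|x|)+o(1).
$$
The function $\widehat\Phi$ is nonzero and supported in $[1,2]$, so only one summand is present. Thus $\|h_L\|_1\gtrsim\|P_Lh_L\|_1\gtrsim1$ for $2^{J_0}<L\leq2^J$, with $J_0$ independent of $J$. Sum over these $L$ with independent random signs. By \eqref{eq:ubp} and the inequalities of Khintchine and Minkowski,
$$
1\gtrsim\mathbb E\Big\|\sum_L\pm h_L\Big\|_1\approx\Big\|\Big(\sum_L|h_L|^2\Big)^{1/2}\Big\|_1\geq\Big(\sum_L\|h_L\|_1^2\Big)^{1/2}\gtrsim(J-J_0)^{1/2}.
$$
This is impossible for large $J$.
\end{proof}

\subsection{The tail of the Born series}

Let $M=2n^2+3n+2$ and $\mathcal P(V)=\sum_{k=1}^{M-1}(-1)^kW_k[V]$.

\begin{prop}\label{prop:tail}
Let $V$ be real with $|V(x)|\les\la x\ra^{-\beta}$.
\begin{enumerate}[i)]
\item If $L_0$ is large, depending on $V$, then $(W-I-\mathcal P(V))(I-P_{\leq L_0})$ has an admissible kernel.
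\item If $H$ has no positive eigenvalues and zero is regular, then $WP_{\leq L_0}$ has an admissible kernel for every $L_0$.
\end{enumerate}
\end{prop}

\begin{proof}
i) We take operator norms on $L^\infty_{-\sigma}$, with $\lambda\geq1$. In $(\mR V)^k$, $k\geq2$, apply \eqref{eq:crude} to the rightmost factor and \eqref{eq:Y} to the others. This gives the bound $C_V^k\lambda^{2a+(k-2)(1-2m)}$. Using $2a+2\leq n$, and \eqref{eq:crude} for a single factor, we get
$$
\|(\mR V)^k\|\leq\lambda^n(C_V/\lambda)^k\quad(k\geq0),\qquad\|\partial_\lambda^j\mR V\|\leq\lambda^n(C_V/\lambda)\quad(j\leq n).
$$
Each term in the Leibniz expansion of $\partial_\lambda^j(\mR V)^k$ has at most $j$ differentiated factors and $j+1$ undifferentiated blocks. Therefore
$$
\|\partial_\lambda^j(\mR V)^k\|\leq k^j\lambda^{(2j+1)n}(C_V/\lambda)^k,\qquad j\leq n.
$$
For $\lambda\geq2C_V$ the Neumann series in \eqref{eq:stat} converges. Its tail is $\mR\Gamma$, where $\Gamma=\sum_{k\geq M}(-1)^kV(\mR V)^{k-1}$ satisfies $\|\partial_\lambda^j\Gamma\|_{L^\infty_{-\sigma}\to L^\infty_\sigma}\les\lambda^{-2n-1}$ for $j\leq n$. By Lemma~\ref{lem:kernel}~i), the piece with $\lambda\approx L$ has Schur norm $O(L^{-1})$. These bounds sum over $L>L_0$.

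ii) For $\lambda\geq0$, the operator $\mR(\lambda)V$ maps the unit ball of $L^\infty_{-\sigma}$ to a uniformly bounded, locally equicontinuous family. It is therefore compact on $L^\infty_{-\sigma}$. Suppose that $u=-\mR(\lambda)Vu$. If $\lambda>0$, then $u$ is bounded, and $u=0$ because $\lambda\notin\mathcal N$. If $\lambda=0$, then $Hu=0$ and $|u|\les\la x\ra^{2m-n}$, so again $u=0$.

By the Fredholm alternative and norm continuity in $\lambda$, the inverse $(I+\mR(\lambda)V)^{-1}$ is locally bounded on $[0,\infty)$. Differentiating it shows that it is tame. Now write $(I+\mR V)^{-1}=I-\mR V(I+\mR V)^{-1}$ in \eqref{eq:stat}, and apply Lemma~\ref{lem:kernel}~ii) to $\Gamma=\chi(\lambda/L_0)V(I+\mR V)^{-1}$.
\end{proof}

\subsection{Failure of the bound for the full wave operator}

\begin{proof}[Proof of Theorem~\ref{thm:main} i)]
Let $Z_N$ be the set of $V\in X_\alpha$ with $\|W\|_{p\to p}\leq N$. For $f\in\mD$, Cook's formula
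$$
Wf=f-i\int_{-\infty}^0e^{itH}Ve^{-itH_0}f\,dt
$$
and dominated convergence show that $V\mapsto Wf\in L^2$ is continuous on $X_\alpha$. This extends to all $f\in L^2$ because $W$ is an isometry. Hence $Z_N$ is closed. By Baire's theorem it suffices to show that $Z_N$ has empty interior.

Suppose that it contains a ball centered at $V_0$. Let $\mathcal B$ be the vector space of $L^2$ bounded operators that are bounded on $L^p$. Proposition~\ref{prop:tail}~i) and the admissibility of $W_kP_{\leq L_0}$ show that $\mathcal P(V)\in\mathcal B$ for every $V$ in the ball.

Now let $V\in X_\alpha$ be arbitrary. The polynomial $\theta\mapsto\mathcal P(V_0+\theta(V-V_0))$ takes values in $\mathcal B$ for small real $\theta$. Its coefficients are linear combinations of $M$ such values, so they lie in $\mathcal B$. Taking $\theta=1$ gives $\mathcal P(V)\in\mathcal B$ for all $V\in X_\alpha$. The same argument for $\theta\mapsto\mathcal P(\theta V)$ then gives $W_1[V]\in\mathcal B$ for all $V\in X_\alpha$. This contradicts Proposition~\ref{prop:firstbad}.
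\end{proof}

\section{Boundedness in the remaining range}\label{sec:bdd}

In this section $V$ is real and $\la x\ra^\beta V\in C^\alpha$, or $\la x\ra^\beta V\in L^\infty$ if $\alpha=0$. The kernel of $P_1$ is a Schwartz function with integral one and vanishing higher moments. Taylor's formula therefore gives
\begin{equation}\label{eq:LP}
|P_\mu V(x)|+|(I-P_{\leq\mu})V(x)|\les\mu^{-\alpha}\la x\ra^{-\beta},\qquad|\partial^\gamma P_\mu V(x)|\les\mu^{|\gamma|-\alpha}\la x\ra^{-\beta}.
\end{equation}

\subsection{The first term of the Born series}

\begin{prop}\label{prop:first}
If $(\alpha,p)$ is good, then $W_1[V]$ is bounded on $L^p$.
\end{prop}

Let $A[U]$ denote the operator $W_1[U]$ for $m=1$. The results of Section~\ref{sec:free} apply to it because $n\geq3$. We recall Yajima's formula \cite{Yaj} for its kernel. Put
$$
\Lambda_U(\tau,\omega)=\frac i{2(2\pi)^n}\int_0^\infty e^{i\rho\tau}\rho^{n-2}\widehat U(\rho\omega)\,d\rho,\qquad(\tau,\omega)\in\R\times S^{n-1}.
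$$
If $\Lambda_U\in L^1$, then $A[U]$ has the kernel
\begin{equation}\label{eq:Yaj}
K_U(x,y)=r^{1-n}\Lambda_U(\tau,\omega),\qquad x=y+r\omega,\quad\tau=y\cdot\omega+\frac r2=\frac{|x|^2-|y|^2}{2|x-y|}.
\end{equation}
When $\widehat U$ has compact support, this follows on writing $\xi-\eta=\rho\omega$ in \eqref{eq:W1} and using
$$
(\rho^2+2\rho\,\omega\cdot\eta-i0)^{-1}=\frac i{2\rho}\int_0^\infty e^{-ir(\rho/2+\omega\cdot\eta)}\,dr.
$$
The general case follows because $\Lambda_{P_{\leq\mu}U}\to\Lambda_U$ in $L^1$. Note that $K_U$ has Schur norm $O(\|\Lambda_U\|_1)$ and that $||x|-|y||\leq2|\tau|$. If $\widehat U$ vanishes on the unit ball, Plancherel's theorem in $\rho$ gives
\begin{equation}\label{eq:planch}
\|\la\tau\ra^N\Lambda_U\|_{L^2(\R\times S^{n-1})}\les\|U\|_{(N)}:=\sum_{|\gamma|\leq N}\|x^\gamma U\|_{H^{\frac{n-3}2}}.
\end{equation}

We need slightly more than integrability of $K_U$. Let $q=1+\frac1{2n}$, so that $q'=2n+1$, and set
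$$
\|h\|_{y,N}=\la y\ra^{\frac{n-1}{q'}}\big\|\la|x|-|y|\ra^Nh(x)\big\|_{L^q_x}.
$$
H\"older's inequality gives $\|h\|_1\les\|h\|_{y,1}$, uniformly in $y$.

\begin{lemma}\label{lem:Lq}
Suppose that $\widehat U$ vanishes on the unit ball and that $|\partial^\gamma b(\xi)|\les\la\xi\ra^{-|\gamma|}$ for all $\gamma$. Then $\|b(D)K_U(\cdot,y)\|_{y,N}\les\|U\|_{(N+1)}$, uniformly in $y$.
\end{lemma}

\begin{proof}
The operator $b(D)$ is bounded on $L^q$, and its kernel decays rapidly outside the unit ball. The weight $\la|x|-|y|\ra^N$ changes by a factor $O(\la x-x'\ra^N)$ between $x$ and $x'$. A decomposition into unit cubes shows that $b(D)$ is bounded for the norm $\|\cdot\|_{y,N}$, uniformly in $y$. So we may take $b=1$.

Let $\kappa=\frac{2(n-1)(q-1)}{2-q}=\frac{2n-2}{2n-1}<1$. By \eqref{eq:Yaj} and H\"older's inequality,
\begin{align*}
\int\la|x|-|y|\ra^{Nq}|K_U|^q\,dx&\les\iint r^{-(n-1)(q-1)}\la\tau\ra^{Nq}|\Lambda_U|^q\,dr\,d\omega\\
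&\les\|\la\tau\ra^{N+1}\Lambda_U\|_2^q\Big(\iint r^{-\kappa}\la y\cdot\omega+\tfrac r2\ra^{-2}\,dr\,d\omega\Big)^{1-\frac q2}.
\end{align*}
The last integral is $O(\la y\ra^{-\kappa})$. For $r\geq\la y\ra$, integrate first in $r$. For $r\leq\la y\ra$, use $\int\la y\cdot\omega+\frac r2\ra^{-2}d\omega\les\la y\ra^{-1}$, which holds because a coordinate of $\omega$ has bounded density when $n\geq3$. Since $\kappa(1-\frac q2)=(n-1)(q-1)$, the lemma follows from \eqref{eq:planch}.
\end{proof}

We also use an elementary observation. Suppose that $e(\xi,\eta)$ has an integrable Fourier transform on $\R^{2n}$. Then the operator with Fourier kernel $e(\xi,\eta)\widehat U(\xi-\eta)$ is an integrable superposition of multiplications by $U$ composed with translations. For every $p$ its norm on $L^p$ is therefore
\begin{equation}\label{eq:ell}
O\big(\|\widehat e\,\|_1\|U\|_\infty\big).
\end{equation}

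\begin{lemma}\label{lem:crit}
Let $1<p<2$ and assume that $s:=(n-1)(\frac1p-\frac12)-1\geq0$. For $\mu\geq32$, let $\widehat{U_\mu}$ be supported in $\mu/2\leq|\xi|\leq2\mu$, and let $|U_\mu|\les\mu^{-s}\la x\ra^{-\beta}$. Then the finite sums $\sum_\mu A[U_\mu]$ are uniformly bounded on $L^p$.
\end{lemma}

\begin{proof}
In the Fourier kernel of $P_{\leq\mu/16}A[U_\mu]$ we have $|\xi|\leq\mu/8$ and $3\mu/8\leq|\eta|\leq3\mu$. By \eqref{eq:ell} this operator has norm $O(\mu^{-2})$, which is summable. It remains to treat $T_\mu=P_{2^\ell\mu}A[U_\mu]$ for each integer $\ell\geq-3$.

For fixed $\ell$, the functions $T_\mu f$ have spectra in dyadic annuli. Since $p\leq2$, Littlewood--Paley theory gives $\|\sum_\mu T_\mu f\|_p^p\les\sum_\mu\|T_\mu f\|_p^p$. It is thus enough to find $\epsilon>0$ with
\begin{equation}\label{eq:goal}
\Big(\sum_\mu\|T_\mu f\|_p^p\Big)^{1/p}\les2^{-\epsilon\ell}\|f\|_p.
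\end{equation}

Let $\Sigma_j=\{j-1\leq|x|<j\}$ for $j\geq1$, and let $T_\mu^{jk}=\mathbf 1_{\Sigma_j}T_\mu\mathbf 1_{\Sigma_k}$. Take $N=(n-1)(n+2)$. Since $x^\gamma U_\mu$ has spectrum in $|\xi|\leq2\mu$, we have $\|U_\mu\|_{(N+1)}\les\mu^{\frac{n-3}2-s}$. Lemma~\ref{lem:Lq}, and the adjoint of \eqref{eq:L2} for $m=1$, give respectively
$$
\|T_\mu^{jk}\|_{1\to q}\les\la j-k\ra^{-N}k^{-\frac{n-1}{q'}}\mu^{\frac{n-3}2-s},\qquad\|T_\mu^{jk}\|_{2\to2}\les2^{-\ell}\mu^{-1-s}.
$$
For $1<r<2$, let $\vartheta=2/r'$ and $\frac1{\tilde r}=\frac{1-\vartheta}q+\frac\vartheta2$, so that $\tilde r>r$. By the Riesz--Thorin theorem,
$$
\|T_\mu^{jk}\|_{r\to\tilde r}\les2^{-\vartheta\ell}\la j-k\ra^{-N(1-\vartheta)}k^{-(n-1)(\frac1r-\frac1{\tilde r})}\mu^{(n-1)(\frac1r-\frac1p)}.
$$
For $r$ close to $p$, on either side, we have $\tilde r>p$. We also have $1-\vartheta\geq\frac1{n-1}$, because $s\geq0$. H\"older's inequality on $\Sigma_j$, whose measure is $O(k^{n-1}\la j-k\ra^{n-1})$, now gives
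$$
\|T_\mu^{jk}\|_{r\to p}\les2^{-\epsilon\ell}\la j-k\ra^{-2}(\mu/k)^{(n-1)(\frac1r-\frac1p)}.
$$

Use this with $\frac1{r_0}=\frac1p+\delta$ and $\frac1{r_1}=\frac1p-\delta$ for a small $\delta>0$. Put $t_\mu=(k/\mu)^{2(n-1)\delta}$ and $\mathcal K(t,f)=\inf_{f=f_0+f_1}(\|f_0\|_{r_0}+t\|f_1\|_{r_1})$. We obtain
$$
\|T_\mu^{jk}f\|_p\les2^{-\epsilon\ell}\la j-k\ra^{-2}\,t_\mu^{-1/2}\mathcal K(t_\mu,\mathbf 1_{\Sigma_k}f).
$$
The $t_\mu$ form a geometric progression whose ratio is independent of $k$, and $(L^{r_0},L^{r_1})_{1/2,p}=L^p$ by \cite[Theorem 5.2.1]{BL}. Hence
$$
\Big(\sum_\mu\|T_\mu^{jk}f\|_p^p\Big)^{1/p}\les2^{-\epsilon\ell}\la j-k\ra^{-2}\|\mathbf 1_{\Sigma_k}f\|_p.
$$
Sum in $k$ by Minkowski's inequality, and take the $\ell^p$ norm in $j$ by Young's inequality. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
We first reduce to $m=1$. Write $T\equiv T'$ if $T-T'$ is bounded on every $L^p$. Let $d=2m-2$, $\tilde\chi=1-\chi$, $b(\xi)=\frac1m\tilde\chi(|\xi|)|\xi|^{-d}$ and $Q=\sum_{j=0}^{m-1}|\xi|^{2j}|\eta|^{d-2j}$. By \eqref{eq:W1}, the operator $W_1[V](I-P_1)-b(D)A[V]$ has Fourier kernel $(2\pi)^{-n}e(\xi,\eta)\widehat V(\xi-\eta)$, where
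$$
e(\xi,\eta)=\frac{\tilde\chi(|\eta|)Q^{-1}-b(\xi)}{|\xi|^2-|\eta|^2}.
$$
The numerator is a smooth function $h(u,v)$ of $u=|\xi|^2$ and $v=|\eta|^2$. It vanishes for $u=v$ and satisfies $|\partial_u^i\partial_v^jh|\les\la u\ra^{-i}\la v\ra^{-j}$. The quotient $h/(u-v)$ satisfies the same bounds with an extra factor $\la u+v\ra^{-1}$. This is clear where $|u-v|\gtrsim\la u+v\ra$. Elsewhere $\la u\ra\approx\la v\ra$, and the quotient equals $\int_0^1\partial_uh(v+t(u-v),v)\,dt$. Therefore
$$
|\partial_\xi^\gamma\partial_\eta^{\gamma'}e|\les\la\xi\ra^{-1-|\gamma|}\la\eta\ra^{-1-|\gamma'|},
$$
and a dyadic decomposition in each variable gives $\widehat e\in L^1$. By \eqref{eq:ell} and the admissibility of $W_1P_1$, we have $W_1[V]\equiv b(D)A[V]$.

Let $V^\flat=P_{\leq16}V$ and $V^\sharp=V-V^\flat$. Since $n\geq3$, two integrations by parts give $|\Lambda_{V^\flat}|\les\la\tau\ra^{-2}$. Thus $A[V^\flat]\equiv0$. Note also that $b(D)$ is bounded on every $L^p$.

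With $\zeta=\xi-\eta$ and $w=2\xi\cdot\zeta/|\zeta|^2$ we have $|\xi|^2-|\eta|^2=|\zeta|^2(w-1)$, and so
$$
\frac1{|\xi|^2-|\eta|^2-i0}=\frac{w^d}{|\xi|^2-|\eta|^2-i0}-\sum_{0\leq j<d}\frac{w^j}{|\zeta|^2}.
$$
Insert this in the Fourier kernel of $b(D)A[V^\sharp]$ and expand the powers of $w$. The last sum produces the operators $f\mapsto b(D)D^\gamma\big[(D^\gamma|D|^{-2|\gamma|-2}V^\sharp)f\big]$ with $|\gamma|<d$. These are bounded on every $L^p$, since symbols of negative order have integrable kernels. Hence
\begin{equation}\label{eq:reduce}
W_1[V]\equiv\sum_{|\gamma|=d}c_\gamma\,b(D)D^\gamma A[U^\gamma],\qquad U^\gamma=D^\gamma|D|^{-2d}V^\sharp,
\end{equation}
where each $b(\xi)\xi^\gamma$ is a symbol of order zero.

Suppose first that $(\alpha,1)$ is good. Then either $\alpha>a$, or $\alpha=a$ is an integer. In both cases $\la x\ra^2V\in H^a$. Since $a+d=\frac{n-3}2$, we get $\|U^\gamma\|_{(2)}<\infty$. By \eqref{eq:reduce} and Lemma~\ref{lem:Lq}, $W_1[V]$ is bounded on $L^1$. It is skew-adjoint, so it is bounded on every $L^p$.

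Otherwise $1<p<\infty$ and $a>0$. Choose $p_*\in(1,2)$ with $\alpha_{p_*}=\max(\alpha_p,0)\leq\alpha$. By \eqref{eq:LP}, the functions $U_\mu=D^\gamma|D|^{-2d}P_\mu V$ satisfy the hypotheses of Lemma~\ref{lem:crit} for the exponent $p_*$, for which $s=\alpha_{p_*}+d$. For $f,g\in\mD$ we have $\la A[U^\gamma]f,g\ra=\sum_{\mu\geq32}\la A[U_\mu]f,g\ra$, with finitely many nonzero terms. So $A[U^\gamma]$ is bounded on $L^{p_*}$. By \eqref{eq:reduce} and Mikhlin's theorem, so is $W_1[V]$. Skew-adjointness and interpolation give the interval $[p_*,p_*']$, which contains $p$.
\end{proof}

\subsection{The intermediate terms of the Born series}

\begin{lemma}\label{lem:multi}
Let $k<M$, $L\geq2$, $1\leq\mu\leq L$ and $|U_i|\les\la x\ra^{-\beta}$. If $\mu<L$, assume also that $|\partial^\gamma U_i|\les\mu^{|\gamma|}\la x\ra^{-\beta}$ for all $\gamma$. Then for $1\leq p\leq\infty$,
$$
\|W_k[U_1,\dots,U_k]P_L\|_{p\to p}\les L^{k(1-2m)+\frac34}\mu^{(n-1)|\frac12-\frac1p|}.
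$$
\end{lemma}

\begin{proof}
Let $K$ be the kernel, and put
$$
\varrho(x,y)=\max\Big(\la|x|-|y|\ra,\ \frac{L|x-y|}{\mu\la x\ra}\Big).
$$
We claim that with $C_0=2n+ka$, which is independent of $N$,
\begin{equation}\label{eq:loc}
|K(x,y)|\les L^{C_0}\Theta_0(x,y)\varrho(x,y)^{-N}.
\end{equation}
Lemma~\ref{lem:kernel}~i) and \eqref{eq:crude} give $|K|\les L^{C_0}\Theta_N$. This proves \eqref{eq:loc} when $\mu=L$, since $|x-y|\les\la x\ra\la|x|-|y|\ra$. When $\mu<L$ it remains to show that
\begin{equation}\label{eq:ang}
|x-y|^N|K(x,y)|\les L^{C_0}\Theta_0(x,y)\big(\mu\la x\ra/L\big)^N.
\end{equation}

Let $\mR_j(\lambda)$ be the $j$th derivative of $\mR(\lambda)$ with respect to $\lambda^{2m}$, and let $G_j=e^{-ix\cdot\xi}\mR_j(|\xi|)e^{ix\cdot\xi}$. Thus $G_j$ is the Fourier multiplier with symbol $j!\,(|\xi+\zeta|^{2m}-|\xi|^{2m}-i0)^{-j-1}$ in the variable $\zeta$. We have
$$
K(x,y)=(2\pi)^{-n}\int e^{i(x-y)\cdot\xi}\psi(|\xi|/L)\,[G_0U_1\cdots G_0U_k](x)\,d\xi.
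$$
Differentiating the symbol gives
$$
\partial_{\xi_i}G_j=-G_{j+1}\,\pi_i(\xi,D),\qquad\pi_i(\xi,\zeta)=\partial_{\xi_i}\big(|\xi+\zeta|^{2m}-|\xi|^{2m}\big).
$$
The polynomial $\pi_i$ is homogeneous of degree $2m-1$ and \emph{vanishes at $\zeta=0$}. The operator $D$ commutes with each $G_j$, so the Leibniz rule distributes these derivatives over the potentials.

Integrate by parts $N$ times in $\xi$. By induction on $N$, for $|\gamma|=N$ the function $(x-y)^\gamma K(x,y)$ is a finite sum of terms
\begin{equation}\label{eq:terms}
L^{2mJ-N-\kappa}\int e^{i(x-y)\cdot\xi}\,b(\xi/L)\,\big[G_{j_1}(\partial^{\gamma_1}U_1)\cdots G_{j_k}(\partial^{\gamma_k}U_k)\big](x)\,d\xi.
\end{equation}
Here $b$ is a fixed smooth function supported in $\frac12\leq|\xi|\leq2$, $J=\sum j_i\leq N$, and $\kappa=\sum|\gamma_i|\geq J$. In polar coordinates the integral in \eqref{eq:terms} is
$$
\int_{L/2}^{2L}\lambda^{n-1}\big[\mR_{j_1}(\partial^{\gamma_1}U_1)\cdots\mR_{j_k}(\partial^{\gamma_k}U_k)v_\lambda\big](x)\,d\lambda,
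$$
where $v_\lambda(z)=\int_{S^{n-1}}b(\lambda\omega/L)e^{i\lambda\omega\cdot(z-y)}d\omega$. Stationary phase gives $|v_\lambda(z)|\les\la z\ra^{\frac{n-1}2}\la y\ra^{-\frac{n-1}2}$. By \eqref{eq:crude},
$$
|\mR_j(\lambda)u(x)|\les L^{a+j(1-2m)}\la x\ra^{j-\frac{n-1}2}\|u\|_{L^\infty_\sigma}.
$$
So \eqref{eq:terms} is bounded by a constant times
$$
L^{n+ka}\la x\ra^N\Theta_0(x,y)\,L^{J-N}(\mu/L)^\kappa.
$$
Since $\kappa\geq J$ and $1\leq\mu\leq L$, we have $L^{J-N}(\mu/L)^\kappa\leq\mu^JL^{-N}\leq(\mu/L)^N$. This proves \eqref{eq:ang}, and hence \eqref{eq:loc}.

Let $\epsilon=\frac1{4n}$, and choose $N$ with $\epsilon(N-n)\geq C_0+2mk$. Where $\varrho>L^\epsilon$, the bound \eqref{eq:loc} gives $|K|\les L^{-2mk}\Theta_n$. Where $\varrho\leq L^\epsilon$, we have
$$
||x|-|y||\leq L^\epsilon,\qquad|x-y|\les L^{2\epsilon}\frac\mu L\min(\la x\ra,\la y\ra).
$$
Any sphere meets a ball of radius $r$ in a set of area $O(r^{n-1})$. For fixed $y$, the set of such $x$ therefore has measure $O\big(L^{2n\epsilon}(\mu\la y\ra/L)^{n-1}\big)$. By Cauchy--Schwarz and \eqref{eq:rows},
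$$
\int_{\varrho\leq L^\epsilon}|K(x,y)|\,dx\les L^{\frac14}(\mu/L)^{\frac{n-1}2}L^{k(1-2m)+\frac n2}=L^{k(1-2m)+\frac34}\mu^{\frac{n-1}2}.
$$
The integral in $y$ is estimated in the same way. This proves the lemma for $p=1,\infty$. Interpolation with \eqref{eq:L2} gives the other exponents.
\end{proof}

\begin{prop}\label{prop:higher}
If $2\leq k<M$, $1\leq p\leq\infty$ and $\alpha\geq\alpha_p$, then $W_k[V]$ is bounded on $L^p$.
\end{prop}

\begin{proof}
The kernel of $W_kP_1$ is admissible. For $L\geq2$ write $V=\sum_{1\leq\mu\leq L}V_\mu$, where $V_\mu=P_\mu V$ for $\mu<L$ and $V_L=(I-P_{\leq L/2})V$. This splits $W_kP_L$ into $O((\log L)^k)$ terms $W_k[V_{\mu_1},\dots,V_{\mu_k}]P_L$. With $\mu=\max_i\mu_i$, Lemma~\ref{lem:multi} and \eqref{eq:LP} bound the norm of each term by a constant times
$$
L^{k(1-2m)+\frac34}\mu^{\alpha_p+2m-1-\alpha}\leq L^{(k-1)(1-2m)+\frac34}\leq L^{-\frac14}.
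$$
The sum over $L$ converges.
\end{proof}

\subsection{The full wave operator}

\begin{proof}[Proof of Theorem~\ref{thm:main} ii)]
For large $L_0$, write
$$
W=WP_{\leq L_0}+(W-I-\mathcal P(V))(I-P_{\leq L_0})+(I+\mathcal P(V))(I-P_{\leq L_0}).
$$
The first two terms are bounded on $L^p$ by Proposition~\ref{prop:tail}. The third is bounded by Propositions~\ref{prop:first} and~\ref{prop:higher}.
\end{proof}

\section{Extension to dispersive estimates}\label{sec:disp}

For odd $n$, Theorem~\ref{thm:disp} follows from Theorem~\ref{thm:main} and \eqref{eq:inter}. So let $n\geq4$ be even, $m=1$, and $\alpha=a=\frac{n-3}2$. Propositions~\ref{prop:tail} and~\ref{prop:higher} still apply, and $A[V^\flat]$ has an admissible kernel. Therefore
\begin{equation}\label{eq:WB}
W=B-\sum_{\mu\geq32}A_\mu,\qquad A_\mu=A[P_\mu V]=-A_\mu^*,
\end{equation}
where $B$ is bounded on every $L^p$. The sum converges in the operator norm on $L^2$, since $\|A_\mu\|_{2\to2}\les\mu^{-a}$.

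Write $K_\mu$ and $\Lambda_\mu$ for the functions in \eqref{eq:Yaj} with $U=P_\mu V$. By \eqref{eq:LP} and Plancherel's theorem,
\begin{equation}\label{eq:Lam}
\|\la\tau\ra^2\partial_\tau^j\Lambda_\mu\|_{L^2(\R\times S^{n-1})}\les\mu^j,\qquad j=-1,0,1,
\end{equation}
where $\partial_\tau^{-1}$ is the Fourier multiplier $(i\rho)^{-1}$. The kernel of $e^{it\Delta}A_\mu$ is $(4\pi it)^{-n/2}I_\mu(w,y)$, with
$$
I_\mu(w,y)=\int e^{i|w-x|^2/4t}K_\mu(x,y)\,dx.
$$
For $s>0$ put $[s]=\min(s,1/s)^{1/4}$.

\begin{lemma}\label{lem:I}
We have $|I_\mu(w,y)|\les\mu^{-1/2}+\big[\mu|t|/\la w+y\ra\big]$.
\end{lemma}

\begin{proof}
Let $v=w+y$. By \eqref{eq:Yaj},
$$
I_\mu=2\int_{S^{n-1}}\int_{y\cdot\omega}^\infty e^{i\phi}\Lambda_\mu(\tau,\omega)\,d\tau\,d\omega,\qquad\partial_\tau\phi=\frac{2\tau-\omega\cdot v}t.
$$
If $\mu|t|\geq\la v\ra$, integrate by parts, placing the antiderivative on $\Lambda_\mu$. By \eqref{eq:Lam} and the inequality $\sup|h|^2\leq2\|h\|_2\|h'\|_2$, the boundary term is $O(\mu^{-1/2})$. The remaining integral is $O(\la v\ra/(\mu|t|))$.

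Otherwise let $\kappa=(\mu|t|/\la v\ra)^{1/2}<1$. The set where $|2\tau-\omega\cdot v|\leq\kappa\la v\ra$ has measure $O(\kappa)$ with respect to $\la\tau\ra^{-2}d\tau\,d\omega$. To see this, integrate first in $\tau$ if $|v|\leq1$, and first in $\omega$ if $|v|>1$. By Cauchy--Schwarz this set contributes $O(\kappa^{1/2})$. For each $\omega$, the rest consists of at most two intervals, on which $\partial_\tau\phi$ is monotone and $|\partial_\tau\phi|\geq\kappa\la v\ra/|t|$. By van der Corput's lemma and \eqref{eq:Lam}, the rest contributes at most a constant times $\frac{|t|}{\kappa\la v\ra}\|\partial_\tau\Lambda_\mu\|_1\les\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disp}]
Lemma~\ref{lem:I} gives $\sum_\mu|I_\mu|\les1$. Thus $e^{it\Delta}\sum_\mu A_\mu$ maps $L^1$ to $L^\infty$ with norm $O(|t|^{-n/2})$. Taking adjoints gives the same bound for $\sum_\mu A_\mu e^{it\Delta}$. By \eqref{eq:inter} and \eqref{eq:WB}, it remains to treat $\sum_{\nu,\mu}A_\nu e^{it\Delta}A_\mu$. We must show that
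$$
\sum_{\nu,\mu}|J_{\nu\mu}(x,y)|\les1,\qquad J_{\nu\mu}(x,y)=\int K_\nu(x,w)I_\mu(w,y)\,dw.
$$

Let $R=\la x\ra+\la y\ra$ and $\epsilon_\mu=\mu^{-1/2}+[\mu|t|/R]$. The triangle inequality gives
$$
\frac R{\la w+y\ra}+\frac{\la w+y\ra}R\les\la|w|-|x|\ra\,\Omega(w),\qquad\Omega(w)=1+\frac{\la w\ra}{\la w+y\ra}.
$$
So Lemma~\ref{lem:I} implies $|I_\mu(w,y)|\les\epsilon_\mu\la|w|-|x|\ra\,\Omega(w)^{1/4}$. Since $q'/4<n-1$, the mean of $\Omega^{q'/4}$ over any sphere centered at the origin is $O(1)$. Also $|K_\nu(x,w)|=|K_\nu(w,x)|$, and $\|K_\nu(\cdot,x)\|_{x,2}\les1$ by Lemma~\ref{lem:Lq}. H\"older's inequality now yields
$$
|J_{\nu\mu}(x,y)|\les\epsilon_\mu\la x\ra^{-\frac{n-1}{q'}}\Big(\int\la|w|-|x|\ra^{-q'}\Omega(w)^{q'/4}\,dw\Big)^{1/q'}\les\epsilon_\mu.
$$
The same estimate for the adjoint $A_\mu e^{-it\Delta}A_\nu$ gives $|J_{\nu\mu}(x,y)|\les\epsilon_\nu$. Consequently
$$
\sum_{\nu,\mu}|J_{\nu\mu}(x,y)|\les\Big(\sum_\mu\epsilon_\mu^{1/2}\Big)^2\les1,
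$$
uniformly in $x$, $y$ and $t\neq0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agm} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 2 (1975), 151--218.

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation spaces. An introduction}, Springer, 1976.

\bibitem{CCV} F. Cardoso, C. Cuevas and G. Vodev, \emph{Dispersive estimates for the Schr\"odinger equation in dimensions four and five}, Asymptot. Anal. 62 (2009); arXiv:0802.1987.

\bibitem{CHHZ} H. Cheng, S. Huang, T. Huang and Q. Zheng, \emph{Pointwise estimates for the fundamental solutions of higher order Schr\"odinger equations in odd dimensions II: high dimensional case}, arXiv:2409.00117.

\bibitem{CMY} H. Cheng, C. Miao and X. Yao, \emph{Endpoint mapping properties of wave operators for Schr\"odinger operators in dimensions $n\geq3$}, arXiv:2610.00869.

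\bibitem{EGG} M. B. Erdo\u{g}an, M. Goldberg and W. R. Green, \emph{Counterexamples to $L^p$ boundedness of wave operators for classical and higher order Schr\"odinger operators}, J. Funct. Anal. 285 (2023); arXiv:2206.12929.

\bibitem{EG} M. B. Erdo\u{g}an and W. R. Green, \emph{Dispersive estimates for the Schr\"odinger equation for $C^{\frac{n-3}2}$ potentials in odd dimensions}, Int. Math. Res. Not. IMRN (2010), 2532--2565.

\bibitem{EG1} M. B. Erdo\u{g}an and W. R. Green, \emph{The $L^p$-continuity of wave operators for higher order Schr\"odinger operators}, Adv. Math. 404 (2022); arXiv:2107.09620.

\bibitem{EG2} M. B. Erdo\u{g}an and W. R. Green, \emph{A note on endpoint $L^p$-continuity of wave operators for classical and higher order Schr\"odinger operators}, J. Differential Equations 355 (2023); arXiv:2207.14264.

\bibitem{GV} M. Goldberg and M. Visan, \emph{A counterexample to dispersive estimates for Schr\"odinger operators in higher dimensions}, Comm. Math. Phys. 266 (2006), 211--238.

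\bibitem{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators II}, Springer, 1983.

\bibitem{MV} S. Moulin and G. Vodev, \emph{Low frequency dispersive estimates for the Schr\"odinger group in higher dimensions}, arXiv:0704.1200.

\bibitem{Per} J. C. Peral, \emph{$L^p$ estimates for the wave equation}, J. Funct. Anal. 36 (1980), 114--145.

\bibitem{SSS} A. Seeger, C. D. Sogge and E. M. Stein, \emph{Regularity properties of Fourier integral operators}, Ann. of Math. (2) 134 (1991), 231--251.

\bibitem{Yaj} K. Yajima, \emph{The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators}, J. Math. Soc. Japan 47 (1995), 551--581.

\end{thebibliography}

\end{document}
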